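\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\rank}{\operatorname{rank}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Y}{\mathcal Y}
\newcommand{\D}{\mathcal D}
\newcommand{\bb}{\mathbf b}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[Omega results without positivity]{Omega results for Riesz sums of $L$-functions\\ without positivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

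\begin{abstract}
We prove $\Omega$-estimates that gain a power of $\log x$ for Riesz sums of Dirichlet series with a functional equation of any integer degree $d\ge2$. Nothing is assumed about the signs or arguments of the coefficients, and large values of both signs are found in every short interval. For the Hecke eigenvalues of a cusp form we obtain
$\sum_{n\le x}\lambda_f(n)=\Omega_\pm\big(x^{1/4}(\log x)^{1/6}(\log\log x)^{-5}\big)$.
The theorem also covers symmetric powers, products of Dirichlet $L$-functions, Dedekind zeta functions, and the classical lattice point problems. It rests on a singly exponential separation bound for sums of $d$-th roots. For $d=2$, this bound says that the squarefree integers up to $N$ split into $O((\log N)^3)$ classes, in each of which every nontrivial signed sum of square roots has modulus at least $\exp(-N^{3/2+o(1)})$.
\end{abstract}

\maketitle

\section{Introduction}
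Since the work of Vorono\"i, the error term in the summatory function of an $L$-function of degree $d$ has been studied through an expansion of the shape
\begin{equation}\label{eq:heur}
x^{\frac{d-1}{2d}}\sum_{n\ge1}b_n\,n^{-\frac{d+1}{2d}}\cos\big(C(nx)^{1/d}+\beta\big).
\end{equation}
The series does not converge absolutely. If its first $N$ terms can be made to point in one direction, it becomes roughly as large as $N^{(d-1)/2d}$. The strength of an $\Omega$-estimate depends on how large $x$ must be taken to arrange this.

When $b_n\ge0$, the box principle allows $\log x$ to be about $N$. This is the origin of the factor $(\log x)^{1/4}$ in Hardy's theorem on the divisor problem \cite{Hardy}. Positivity is equally essential in the refinements of Hafner \cite{Hafner}, Soundararajan \cite{Sound} and Lamzouri \cite{Lamzouri}. It is also the first hypothesis in the recent general theorem of Roy, Sahoo and Vatwani \cite{RSV} on Riesz sums, which is our starting point.

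The coefficients of most $L$-functions change sign. The phases must then be prescribed one at a time, as in Kronecker's theorem, and this calls for lower bounds on integer combinations of the numbers $n^{1/d}$. The available effective bounds are doubly exponential in the number of terms. Accordingly, the estimate of Hafner and Ivi\'c \cite{HI} for a cusp form $f$ is
\begin{equation}\label{eq:HI}
\sum_{n\le x}\lambda_f(n)=\Omega_\pm\Big(x^{1/4}\exp\big(c(\log_2x)^{1/4}(\log_3x)^{-3/4}\big)\Big),
\end{equation}
which gains less than any power of $\log x$. Throughout, $\log_j$ is the $j$-th iterate of the logarithm.

In this paper we remove the positivity hypothesis in every integer degree and still gain a power of $\log x$. We do not need to control all the frequencies at once. It is enough to control a proportion $(\log N)^{-O(1)}$ of them, and for such a proportion we prove a singly exponential bound. The consequences include the following.
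\begin{itemize}
\item \textbf{Cusp forms.} The exponential factor in \eqref{eq:HI} is replaced by $(\log x)^{1/6}(\log_2x)^{-5}$.
\item \textbf{Higher degree.} Symmetric power $L$-functions and products of Dirichlet $L$-functions gain an explicit power of $\log x$, for every order of smoothing $0\le\rho<(d-1)/2$.
\item \textbf{Signs and location.} For real coefficients, large values of both signs occur in every interval $[x,x+x^{1-1/d+\epsilon}]$. This applies to the circle, ellipse, sphere and Piltz problems.
\end{itemize}

\section{Main results}
For a Dirichlet series $\phi(s)=\sum a_nn^{-s}$ and $\rho\ge0$, we consider
\[
A^\rho(x)=\frac1{\Gamma(\rho+1)}\sum_{n\le x}a_n(x-n)^\rho,\qquad E_\rho(x)=A^\rho(x)-Q_\rho(x),
\]
where $Q_\rho$ is the usual main term, specified in Section \ref{sec:frame}. We write $f=\Omega(g)$ if $\limsup|f|/g>0$, and $f=\Omega_\pm(g)$ if $\limsup f/g>0>\liminf f/g$. The examples are stated first, and the general result is Theorem \ref{thm:main}.

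\subsection{Application to classical problems}
\begin{theorem}\label{thm:cusp}
Let $f$ be a holomorphic newform with trivial character, or a Hecke--Maass cusp form for $\mathrm{SL}_2(\Z)$, with normalized Hecke eigenvalues $\lambda_f(n)$. Then
\[
\sum_{n\le x}\lambda_f(n)=\Omega_\pm\big(x^{1/4}(\log x)^{1/6}(\log_2x)^{-5}\big).
\]
For Ramanujan's function, $\sum_{n\le x}\tau(n)=\Omega_\pm\big(x^{23/4}(\log x)^{1/6}(\log_2x)^{-5}\big)$.
\end{theorem}

\begin{theorem}\label{thm:higher}
Let $d\ge2$, and let $\phi(s)$ be one of the following:
\begin{enumerate}
\item $L(s,\operatorname{sym}^{d-1}f)$, where $f$ is a holomorphic Hecke cusp form for $\mathrm{SL}_2(\Z)$;
\item a product of $d$ Dirichlet $L$-functions with primitive characters;
\item $\zeta_{\mathbb K}(s)^k$, where $\mathbb K$ is a number field and $k[\mathbb K:\Q]=d$.
\end{enumerate}
Then for $0\le\rho<(d-1)/2$ we have $E_\rho(x)=\Omega\big(x^\theta(\log x)^\kappa(\log_2x)^{-5}\big)$, where
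\[
\theta=\frac{(d-1)(2\rho+1)}{2d},\qquad \kappa=\frac{d-1-2\rho}{d\,(\varphi(d)+2)},
\]
and $\varphi$ is Euler's function. If the coefficients are real, $\Omega$ may be replaced by $\Omega_\pm$.
\end{theorem}

\begin{theorem}\label{thm:lattice}
If $a_n$ counts the representations of $n$ by $u^2+v^2$, or by $u^2+5v^2$, then for $0\le\rho<1/2$,
\[
E_\rho(x)=\Omega_\pm\big(x^{(2\rho+1)/4}(\log x)^{(1-2\rho)/6}(\log_2x)^{-5}\big).
\]
If $a_n$ counts the representations of $n$ as a sum of three squares, then for $0\le\rho<1$ and $\epsilon>0$,
\[
E_\rho(x)=\Omega_\pm\big(x^{(1+\rho)/2}(\log x)^{(1-\rho)/3-\epsilon}\big).
\]
\end{theorem}

In all three theorems, for any fixed $\epsilon>0$ and all large $x$, values of the stated order occur in $[x,x+x^{1-1/d+\epsilon}]$. Here $d=2$ in Theorems \ref{thm:cusp} and \ref{thm:lattice}.

\subsection{The general framework}\label{sec:frame}
\begin{definition}
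Let $d\ge2$ be an integer. The class $\mathcal C_d$ consists of pairs $\phi(s)=\sum a_nn^{-s}$, $\psi(s)=\sum b_nn^{-s}$ with complex coefficients, each absolutely convergent in some half-plane, with the following properties.
\begin{enumerate}
\item $\phi$ continues meromorphically to $\C$, with finitely many poles and with polynomial growth in vertical strips.
\item For some $\delta>0$ and $\omega\ne0$ we have
\[
\mathcal G(s)\phi(s)=\omega\,\overline{\mathcal G(\delta-\bar s)}\,\psi(\delta-s),\qquad \mathcal G(s)=Q^s\prod_i\Gamma(\alpha_is+\beta_i),
\]
where the product is finite, $Q>0$, $\alpha_i>0$, $2\sum\alpha_i=d$, and $\sum\beta_i$ is real.
\end{enumerate}
\end{definition}

Put
\[
\sigma=\frac\delta2+\frac{2\rho+1}{2d},\qquad \theta=\delta+\rho-\sigma,\qquad D=\varphi(d),\qquad \nu=\frac2{D+2}.
\]
Let $Q_\rho(x)$ be the sum of the residues of $\phi(s)\Gamma(s)x^{s+\rho}/\Gamma(s+\rho+1)$ in $\Re s\ge\delta-\sigma$. Including finitely many further residues would change it by $o(x^\theta)$. The symbol $\sum^\flat$ denotes a sum over \emph{$d$-free} integers, that is, positive integers not divisible by the $d$-th power of a prime.

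\begin{theorem}\label{thm:main}
Let $(\phi,\psi)\in\mathcal C_d$ and $\rho\ge0$. There are constants $c,H_0>0$ with the following property. Let $H_0\le H\le x^{1/d}$ and put $N=(\log H)^\nu(\log_2H)^{-2}$. Then for $G=\Re E_\rho$ or $G=\Im E_\rho$, there are points $y_+,y_-\in[x,x+Hx^{1-1/d}]$ with
\begin{equation}\label{eq:main}
\pm\frac{G(y_\pm)}{y_\pm^{\theta}}\ \ge\ \frac c{(\log N)^3}\sideset{}{^\flat}\sum_{n\le N}\frac{|b_n|}{n^{\sigma}}\ -\ 1 .
\end{equation}
If the $a_n$ are real, one may take $G=E_\rho$.
\end{theorem}

No Euler product, pole, or bound of Ramanujan type is required. Let $\sigma^\flat$ be the abscissa of convergence of $\sum^\flat|b_n|n^{-s}$. If $\sigma<\sigma^\flat$, the sum in \eqref{eq:main} exceeds $N^{\sigma^\flat-\sigma-\epsilon}$ for arbitrarily large $N$. Taking $H=x^{1/d}$ gives the following.

\begin{corollary}
If $\sigma<\sigma^\flat$, then $E_\rho(x)=\Omega\big(x^\theta(\log x)^{\nu(\sigma^\flat-\sigma)-\epsilon}\big)$ for every $\epsilon>0$. For real $a_n$ this holds with $\Omega_\pm$.
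\end{corollary}

We now state the Diophantine input. For a given $d$, call a finite set $\D$ of positive integers \emph{$B$-separated} if
\[
\Big|\sum_{n\in\D}e_n\,n^{1/d}\Big|\ge e^{-B}\qquad\text{for all nonzero }(e_n)\in\{0,\pm1,\pm2\}^{\D}.
\]

\begin{theorem}\label{thm:sep}
For each $d\ge2$ there is a constant $C\ge1$ such that the following holds for large $N$. Every set of $M\ge1$ $d$-free integers not exceeding $N$ has a $B$-separated subset of size $\gg_d M/(\log N)^2$, where
\[
B=C\,M^{1+D/2}(\log N)^{1+D}.
\]
Consequently, the $d$-free integers up to $N$ can be partitioned into $O_d((\log N)^3)$ sets, each of which is $CN^{1+D/2}(\log N)^{1+D}$-separated.
\end{theorem}

\section{Connections to earlier work}
\subsection{Comparison to known Omega results}
Estimates of order $x^\theta$ for general functional equations go back to Chandrasekharan and Narasimhan \cite{CN}. For values of that order in short intervals, see Ivi\'c \cite{Ivic} and Lau, Liu and Wu \cite{LLW}. Gangadharan \cite{Gang} made the use of Kronecker's theorem quantitative. Corr\'adi and K\'atai \cite{CK} refined his method and obtained the factor in \eqref{eq:HI} for negative values in the divisor problem and positive values in the circle problem. Their bounds are recorded in \cite{Lamzouri} as the strongest known for those signs. Theorems \ref{thm:cusp}--\ref{thm:lattice} improve on \cite{CK} and \cite{HI}. We know of no published estimate that gains a power of $\log x$ for an entire $L$-function.

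For $b_n\ge0$, the papers \cite{Hafner,Sound,Lamzouri,KM,RSV} reach $(\log x)^{\sigma_b-\sigma}$, where $\sigma_b$ is the abscissa of absolute convergence of $\psi$, together with further iterated logarithms. For the signs that they treat, those estimates remain stronger than ours.

\subsection{An overview of the method}
The standard effective lower bound for a nonzero signed sum of $M$ square roots comes from taking a norm, and is doubly exponential in $M$; see \cite{BFMS} and the recent refinement \cite{AFIT}. Eisenbrand, Haeberle and Singer \cite{EHS} obtain a singly exponential bound from the subspace theorem. Their constant depends ineffectively on the radicands, so it cannot be used here.

Suppose that Theorem \ref{thm:sep} fails. Then many radicals lie extremely close to the span of $r$ of them. From this we construct a large set of algebraic points in $\C^r$, most of whose conjugates lie extremely close to a few parallel hyperplanes. An interpolation determinant formed from these points is then small on average over the embeddings, rather than at a single embedding. Taking its norm therefore loses nothing from the exponentially large degree of the field.

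Interpolation determinants were introduced by Laurent \cite{Laurent}. To show that ours is nonzero, we prove a zero estimate in the style of Masser \cite{Masser} and Philippon \cite{Philippon}, from whom we take the use of translates, stabilizers and B\'ezout's inequality. Their arguments require a box whose side is proportional to the dimension. We reduce the side to a logarithm by means of an isoperimetric inequality. The passage from separation to large values uses a classical Riesz product.

\section{Preliminary lemmas}
The first lemma is a smoothed Vorono\"i formula; compare \cite{CN,LLW}. Put $F(t)=t^{-d\theta}E_\rho(t^d)$.

\begin{lemma}\label{lem:vor}
Let $(\phi,\psi)\in\mathcal C_d$ and $\rho\ge0$. There are constants $C_0,\epsilon_0>0$, $C_\pm\ne0$ and $J\in\mathbb N$ such that, with $\lambda_n=C_0n^{1/d}$, for large $t_0$ and smooth $g$ supported in $[t_0,2t_0]$,
\[
\int Fg=\sum_{n\ge1}\frac{b_n}{n^\sigma}\int g(t)\big(C_+e^{i\lambda_nt}+C_-e^{-i\lambda_nt}\big)\,dt
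+O\Big(t_0^{-\epsilon_0}\|g\|_1+t_0^{-1/2}\|g^{(J)}\|_1\Big).
\]
\end{lemma}

\begin{proof}
Write $s=\delta-\sigma-w/d$, $\tilde g(w)=\int g(t)t^{-w}dt$, and $Z(s)=\phi(s)\Gamma(s)/\Gamma(s+\rho+1)$. For $\Re s$ large we have $\int_0^\infty A^\rho(x)x^{-s-\rho-1}dx=Z(s)$. By Mellin inversion,
\[
\int t^{-d\theta}A^\rho(t^d)g(t)\,dt=\frac1{2\pi i}\int Z(s)\tilde g(w)\,ds
\]
along a vertical line with $\Re s$ large. Move the line to $\Re w=a$, where $a\ge2$ is chosen so that $\psi(\sigma+a/d)$ converges absolutely and the line avoids the poles of $\phi$ and of the gamma factors. The poles with $\Re s\ge\delta-\sigma$ account for $Q_\rho$. The others contribute $O(t_0^{-\epsilon_0}\|g\|_1)$ for some $0<\epsilon_0\le1/2$.

On the new line the functional equation gives $Z(s)=\mathcal K(w)\psi(\sigma+w/d)$, where
\[
\mathcal K(w)=\omega\,\frac{\Gamma(s)\,\overline{\mathcal G(\delta-\bar s)}}{\Gamma(s+\rho+1)\,\mathcal G(s)} .
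\]
We have $\sum\alpha_i/d=1/2$, $\sum\Im\beta_i=0$ and $\frac d2(2\sigma-\delta)=\rho+\frac12$. Hence, as $\Im w\to\pm\infty$, Stirling's formula gives
\[
\log\mathcal K(w)=(w-\tfrac12)\log w\mp\tfrac{i\pi}2w+c'w+c''_\pm+O(1/|w|)
\]
with $c'$ real. For suitable constants it follows that, on the whole line,
\[
d^{-1}\mathcal K(w)=C_0^{-w}\,\Gamma(w)\big(C_+e^{i\pi w/2}+C_-e^{-i\pi w/2}\big)+O(|w|^{a-3/2}).
\]
Integrate $e^{-zt}=\frac1{2\pi i}\int_{(a)}\Gamma(w)(zt)^{-w}dw$ against $g$, and let $z\to\mp i\lambda_n$ from the right half-plane. This yields
\[
\frac1{2\pi i}\int_{(a)}\Gamma(w)e^{\pm i\pi w/2}\lambda_n^{-w}\tilde g(w)\,dw=\int g(t)e^{\pm i\lambda_nt}dt,
\]
and so the main term. Finally, fix an integer $J>a$. We have $\tilde g(w)\ll t_0^{-a}\|g\|_1$, and for $|w|\ge t_0$ integration by parts gives $\tilde g(w)\ll t_0^{-a}(t_0/|w|)^J\|g^{(J)}\|_1$. The error in $\mathcal K$ therefore contributes $O\big(t_0^{-1/2}(\|g\|_1+\|g^{(J)}\|_1)\big)$.
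\end{proof}

The next two lemmas are standard. By a \emph{$T$-set} we mean the common zero set in $\C^r$ of a family of polynomials of degree at most $T$. Components are always irreducible components.

\begin{lemma}\label{lem:bez}
If $Y\subseteq\C^r$ is an irreducible variety and $X$ is a $T$-set, then the components $Y'$ of $Y\cap X$ satisfy
$\sum_{Y'}\deg(Y')\,T^{\dim Y'}\le\deg(Y)\,T^{\dim Y}$.
\end{lemma}

\begin{proof}
This is clear if $Y\subseteq X$. Otherwise, intersect $Y$ with the zero set of a defining polynomial of $X$ that does not vanish identically on $Y$. The resulting components $Y_j$, if any, have dimension $\dim Y-1$, and $\sum\deg Y_j\le T\deg Y$ by B\'ezout's theorem. Each $Y'$ is a component of some $Y_j\cap X$, so the result follows by induction on $\dim Y$.
\end{proof}

\begin{lemma}\label{lem:iso}
If $A\subset\Z^h$ has $q\ge1$ elements, then there are at most $q\log q$ pairs $(a,j)$ with $a\in A$ and $a-\mathbf e_j\in A$. Here $\mathbf e_j$ is the $j$-th unit vector.
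\end{lemma}

\begin{proof}
A line in direction $\mathbf e_j$ containing $t\ge1$ points of $A$ supplies at most $t-1\le t\log t$ pairs. Let $U$ be uniformly distributed on $A$. The sum of $t\log t$ over these lines is $q$ times the entropy of $U_j$ conditional on the other coordinates. By the chain rule, these conditional entropies add up to at most the entropy of $U$, which is $\log q$.
\end{proof}

From now on $k=\Q(e^{2\pi i/d})$, a field of degree $D$.

\begin{lemma}\label{lem:gal}
Let $\gamma_1,\dots,\gamma_m$ be positive $d$-th roots of positive integers, with $\gamma_i/\gamma_j\notin k$ for $i\ne j$. Let $c_1,\dots,c_m\in\Z^r$. Suppose that $m=\mu r$, and that $|I|\le\mu\rank\{c_i:i\in I\}$ for every $I\subseteq\{1,\dots,m\}$. Then for every subspace $V\subseteq\C^r$, at least $\mu\codim V$ of the vectors $v_i=c_i/\gamma_i$ have images in $\C^r/V$ that are linearly independent over $\Q$.
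\end{lemma}

\begin{proof}
Let $K=k(\gamma_1,\dots,\gamma_m)$. The group $\mathfrak G=\Gal(K/k)$ acts on $K^r$ coordinatewise. The $v_i$ are nonzero eigenvectors, belonging to distinct $k$-valued characters. Hence $W=\sum kv_i$ has dimension $m$ over $k$, and each $\mathfrak G$-stable $k$-subspace of $W$ is spanned by some of the $v_i$.

For a $K$-subspace $V\subseteq K^r$, put $f(V)=\dim_k(W\cap V)-\mu\dim_KV$. Then
\[
f(V+V')+f(V\cap V')\ge f(V)+f(V').
\]
So the sum of two maximizers of $f$ is a maximizer, and there is a unique largest maximizer $V_0$. As $\mathfrak G$ preserves $f$, it preserves $V_0$. Thus $W\cap V_0$ is spanned by the $v_i$ with $i$ in some set $I$. The corresponding $c_i$ lie in $V_0$, so $|I|\le\mu\dim_KV_0$. This proves that $f\le0$ everywhere.

For a complex subspace $V$, apply this to $V\cap K^r$, whose dimension over $K$ is at most $\dim V$. The image of $W$ in $\C^r/V$ then has dimension at least $m-\mu\dim V=\mu\codim V$ over $k$. Since independence over $k$ implies independence over $\Q$, the lemma follows.
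\end{proof}

\section{Proof of Theorem \ref{thm:sep}}
\subsection{A key proposition}
\begin{proposition}\label{prop:zero}
Let $v_1,\dots,v_m\in\C^r$, and let $T,L$ be positive integers with $L!\ge2m$. Suppose that
\begin{equation}\label{eq:mu}
\mu\ge8\log(2T)\log\big(3r\log(2T)\big),
\end{equation}
and that for every subspace $V\subseteq\C^r$, at least $\mu\codim V$ of the $v_i$ are linearly independent over $\Q$ modulo $V$. Then no nonzero polynomial of degree at most $T$ vanishes at all the points $\sum z_iv_i$ with $z\in\{0,1,\dots,L\}^m$.
\end{proposition}

\begin{proof}
Suppose that $P$ is such a polynomial. For $\bb\in\{0,\dots,L\}^m$, let
\[
X_\bb=\Big\{x\in\C^r:\ P\Big(x+\sum z_iv_i\Big)=0\text{ for all integers }0\le z_i\le\bb_i\Big\}.
\]
This is a $T$-set, it contains $0$, and it is not all of $\C^r$. Let $\Y_\bb$ be its set of components. Give an irreducible variety $Y$ the weight
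\[
w(Y)=\deg(Y)\,(2T)^{-\codim Y},
\]
and extend $w$ additively to finite families. By Lemma \ref{lem:bez}, if $Y$ is not contained in a $T$-set $X$, then the components of $Y\cap X$ have total weight at most $w(Y)/2$.

Put $\Phi(\bb)=w(\Y_\bb)$ and $\Psi(\bb)=-\log\Phi(\bb)$. Taking $Y=\C^r$, we see that $\Phi(\bb)\le1/2$, and that $X_\bb$ has at most $T^h$ components of codimension $h$. Every component $Y$ satisfies $(2T)^{-\codim Y}\le\Phi(\bb)$. Therefore
\begin{equation}\label{eq:range}
\log2\le\Psi(\bb)\le\codim(Y)\log(2T)\le r\log(2T)\qquad(Y\in\Y_\bb).
\end{equation}
We will show that $\Psi$ decays too quickly for this as $\bb$ decreases. In Steps 1 and 2 we assume that all $\bb_i\ge1$, and we put
\[
\partial_i=w\big(\Y_\bb\setminus(\Y_\bb+v_i)\big)=w\big(\{Y\in\Y_\bb:\ Y-v_i\notin\Y_\bb\}\big).
\]

\emph{Step 1: an upper bound for $\partial_i$.} Let $X'\subseteq X$ be $T$-sets, with sets of components $\Y'$ and $\Y$. Each $Y'\in\Y'\setminus\Y$ lies strictly inside some $Y\in\Y$. This $Y$ is not contained in $X'$, so $Y\notin\Y'$, and $Y'$ is a component of $Y\cap X'$. Hence $w(\Y'\setminus\Y)\le\frac12w(\Y\setminus\Y')$. It follows that
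\[
w(\Y'\setminus\Y)\le w(\Y)-w(\Y'),\qquad w(\Y\setminus\Y')\le2\big(w(\Y)-w(\Y')\big).
\]
Both $X_\bb$ and $X_\bb+v_i$ are $T$-sets contained in $X_{\bb-\mathbf e_i}$, and the components of each have total weight $\Phi(\bb)$. Applying the first inequality to the former and the second to the latter, we obtain
\begin{equation}\label{eq:step1}
\partial_i\le w(\Y_\bb\setminus\Y_{\bb-\mathbf e_i})+w\big(\Y_{\bb-\mathbf e_i}\setminus(\Y_\bb+v_i)\big)\le3\big(\Phi(\bb-\mathbf e_i)-\Phi(\bb)\big).
\end{equation}

\emph{Step 2: a lower bound for $\sum\partial_i$.} Divide $\Y_\bb$ into classes of varieties that are translates of one another. Consider a class with $q$ members of codimension $h$, so that $q\le T^h$. Its members have the same weight and the same stabilizer $V=\{x:Y+x=Y\}$. Being an algebraic subgroup of $\C^r$, $V$ is a linear subspace, and $\codim V\ge h$.

Choose a set $I$ of at least $\mu h$ indices such that the $v_i$, $i\in I$, are independent over $\Q$ modulo $V$. Then $\Z^I$ acts freely on the translates of $Y$. Apply Lemma \ref{lem:iso} in each orbit. Of the $q|I|$ pairs $(Y,i)$ with $Y$ in the class and $i\in I$, at most $q\log q\le qh\log T$ satisfy $Y-v_i\in\Y_\bb$. Since $\mu\ge2\log T$, at least $q\mu h/2$ pairs do not. Summing over the classes and using \eqref{eq:range}, we get
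\begin{equation}\label{eq:step2}
\sum_{i=1}^m\partial_i\ge\frac\mu2\sum_{Y\in\Y_\bb}w(Y)\codim Y\ge\frac{\mu\,\Phi(\bb)\Psi(\bb)}{2\log(2T)}.
\end{equation}

\emph{Step 3: a random descent.} Since $\partial_i\le\Phi(\bb)$, \eqref{eq:step1} gives
\[
\Psi(\bb)-\Psi(\bb-\mathbf e_i)\ge\log\Big(1+\frac{\partial_i}{3\Phi(\bb)}\Big)\ge\frac{\partial_i}{4\Phi(\bb)}.
\]
Together with \eqref{eq:step2}, this shows that whenever all $\bb_i\ge1$,
\begin{equation}\label{eq:decay}
\frac1m\sum_{i=1}^m\Psi(\bb-\mathbf e_i)\le\exp\Big(-\frac\mu{8m\log(2T)}\Big)\Psi(\bb).
\end{equation}
Start at $\bb^{(0)}=(L,\dots,L)$. For $1\le t\le m$ put $\bb^{(t)}=\bb^{(t-1)}-\mathbf e_{i_t}$, where the $i_t$ are independent uniformly random indices. Let $\Psi_t=\Psi(\bb^{(t)})$ if all coordinates of $\bb^{(t)}$ are positive, and $\Psi_t=0$ otherwise. Applying \eqref{eq:decay} $m$ times, and then \eqref{eq:range} and \eqref{eq:mu}, we find
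\[
\mathbb E\,\Psi_m\le\exp\Big(-\frac\mu{8\log(2T)}\Big)\,r\log(2T)\le\frac13 .
\]
On the other hand, the probability that some index is drawn at least $L$ times is at most $m\binom mLm^{-L}\le m/L!\le1/2$. So \eqref{eq:range} gives $\mathbb E\,\Psi_m\ge\frac12\log2>\frac13$, a contradiction.
\end{proof}

\subsection{Deducing Theorem \ref{thm:sep} from Proposition \ref{prop:zero}}
The second assertion of the theorem follows from the first by repeatedly removing a separated subset. We prove the first. Implied constants depend only on $d$, and not on $C$.

Let $S$ be the given set. At the cost of a constant factor in its size, we may assume that each prime dividing $d$ has the same exponent in all members of $S$. Primes not dividing $d$ are unramified in $k$. So if $(n/n')^{1/d}\in k$ with $n,n'\in S$, every prime has exponents in $n$ and $n'$ that are congruent modulo $d$, and hence $n=n'$.

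Put $\eta=e^{-B}$ and $\mu=\lceil C_1(\log N)^2\rceil$, where $C_1=C_1(d)$ is chosen below. Let $\D\subseteq S$ be a maximal $B$-separated subset. We assume that $|S|\ge\mu|\D|$ and derive a contradiction.

\emph{Step 1: a balanced configuration.} For $c\in\Z^\D$, let $\Lambda(c)=\frac12\sum_{n\in\D}c(n)n^{1/d}$. For every $n\in S$ there is a vector $c_n\in\Z^\D$ with
\begin{equation}\label{eq:near}
\|c_n\|_\infty\le4,\qquad|\Lambda(c_n)-n^{1/d}|\le\eta .
\end{equation}
This is clear for $n\in\D$. For $n\notin\D$, maximality provides a combination on $\D\cup\{n\}$ of modulus less than $\eta$, in which $n^{1/d}$ has coefficient $\pm1$ or $\pm2$. Dividing by that coefficient gives \eqref{eq:near}. Note that $c_n\ne0$.

Choose a minimal nonempty set $I\subseteq S$ with $|I|\ge\mu\rank\{c_n:n\in I\}$. One exists because $S$ has this property. Let $r$ be the rank and $m=|I|$. By minimality, $m=\mu r$, and every subset of $I$ has size at most $\mu$ times its rank.

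Identify the span of these $c_n$ with $\Q^r$ by projecting onto $r$ suitable coordinates. We obtain vectors $c_1,\dots,c_m\in\Z^r$, radicals $\gamma_1,\dots,\gamma_m\in[1,N]$, and a linear form $\Lambda$ on $\C^r$ with real coefficients, such that
\[
\|c_i\|_\infty\le4,\qquad|\Lambda(c_i)-\gamma_i|\le\eta,
\]
and the hypotheses of Lemma \ref{lem:gal} hold. Since $\Lambda(c_1)\ge1/2$, we may order the coordinates so that the first coefficient $\Lambda_1$ of $\Lambda$ satisfies $|\Lambda_1|\ge1/(8r)$.

\emph{Step 2: a nonzero algebraic integer.} Let $L=\lceil\log N\rceil$, so that $L!\ge2m$ for large $N$. Let $\mathcal U$ be the set of integers of $k$ all of whose conjugates have modulus at most $4L\sqrt{Dm}$, and put
\begin{equation}\label{eq:ell}
\ell=|\mathcal U|\ll(mL^2)^{D/2},\qquad T=2r\ell,\qquad R=\binom{T+r}r .
\end{equation}
As $r<m\le N$, we have $\log(2T)\ll\log N$, so \eqref{eq:mu} holds for a suitable $C_1$. By Lemma \ref{lem:gal} and Proposition \ref{prop:zero}, there is a set $\mathcal Z\subseteq\{0,\dots,L\}^m$ of size $R$ such that
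\[
\Delta=\det\big(p_z^{\alpha}\big)_{z\in\mathcal Z,\ |\alpha|\le T}\ne0,\qquad\text{where } p_z=\sum_{i=1}^m\frac{z_ic_i}{\gamma_i}\in\C^r .
\]
Here $p^\alpha=p_1^{\alpha_1}\cdots p_r^{\alpha_r}$ runs over the monomials of degree at most $T$.

Replacing each $1/\gamma_i$ by a variable $t_i$ turns $\Delta$ into a polynomial with integer coefficients. We claim that its degree in $t_i$ is at most $\sum_{|\alpha|\le T}\alpha_1=RT/(r+1)$. Indeed, a linear change of coordinates in $\C^r$ multiplies the polynomial by a nonzero constant. After a change that makes $c_i$ the first unit vector, $t_i$ occurs only in the first coordinate of each point, and it occurs linearly. This proves the claim. Consequently
\[
\Delta'=\Delta\cdot(\gamma_1\cdots\gamma_m)^{RT/(r+1)}
\]
is a nonzero integer of the Galois field $K=k(\gamma_1,\dots,\gamma_m)$. For every $\tau\in\Gal(K/\Q)$,
\begin{equation}\label{eq:denom}
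|\tau\Delta'|\le N^{\mu RT}|\tau\Delta| .
\end{equation}

\emph{Step 3: most conjugate points lie near $\ell$ hyperplanes.} For $\tau\in\Gal(K/\Q)$, the number $\xi_i(\tau)=\gamma_i/\tau\gamma_i$ is a $d$-th root of unity. Since $\tau p_z=\sum z_i\xi_i(\tau)c_i/\gamma_i$, we have
\begin{equation}\label{eq:hyp}
|\Lambda(\tau p_z)-u_z(\tau)|\le mL\eta,\qquad\text{where } u_z(\tau)=\sum_iz_i\xi_i(\tau).
\end{equation}
The number $u_z(\tau)$ is an integer of $k$, with conjugates $\sum z_i\xi_i(\tau)^a$ for $a\in(\Z/d\Z)^\times$.

For $g\in\Gal(K/k)$ we have $\xi_i(g\tau)=\xi_i(g)\xi_i(\tau)$. For each such $a$, the functions $\xi_i^a$ restrict to distinct characters of $\Gal(K/k)$. Averaging over $\tau$ one coset at a time, orthogonality gives
\[
\mathbb E_\tau\sum_{a}\Big|\sum_iz_i\xi_i(\tau)^a\Big|^2=D\sum_iz_i^2\le DmL^2 .
\]
So for each $z$, we have $u_z(\tau)\notin\mathcal U$ for at most a proportion $1/16$ of the $\tau$. If $R(\tau)$ is the number of $z\in\mathcal Z$ with $u_z(\tau)\notin\mathcal U$, then
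\begin{equation}\label{eq:bad}
\mathbb E_\tau R(\tau)\le R/16 .
\end{equation}

\emph{Step 4: the norm.} The polynomial
\[
\Pi(X)=\prod_{u\in\mathcal U}\frac{\Lambda(X)-u}{\Lambda_1}
\]
has total degree $\ell$ and is monic of degree $\ell$ in $X_1$. In the determinant $\tau\Delta=\det((\tau p_z)^\alpha)$, replace each monomial $X^\alpha$ with $\alpha_1\ge\ell$ by $\Pi(X)X^\alpha/X_1^\ell$. This change of columns is unitriangular with respect to the degree in $X_1$, so the determinant is unchanged. The number of columns replaced is
\[
\binom{T-\ell+r}r=R\prod_{j=1}^r\Big(1-\frac\ell{T+j}\Big)\ge R\Big(1-\frac{r\ell}T\Big)=\frac R2 .
\]

For large $N$, each coordinate of $\tau p_z$ and each factor of $\Pi(\tau p_z)$ has modulus at most $N^3$. So every entry has modulus at most $N^{3T}$. If $u_z(\tau)\in\mathcal U$, then by \eqref{eq:hyp} one factor of $\Pi(\tau p_z)$ has modulus at most $N^3\eta$. In that case the entries of row $z$ in the replaced columns have modulus at most $N^{3T}\eta$.

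Each term in the expansion of the determinant contains at least $R/2-R(\tau)$ such entries. Also $R\le(r+1)^T\le N^T$, so there are at most $N^{RT}$ terms. Hence
\[
|\tau\Delta|\le N^{4RT}\,\eta^{R/2-R(\tau)} .
\]
The norm of $\Delta'$ is a nonzero rational integer. By \eqref{eq:denom} and \eqref{eq:bad},
\[
0\le\mathbb E_\tau\log|\tau\Delta'|\le(\mu+4)RT\log N-\tfrac7{16}RB .
\]
Since $\mu T=2m\ell$ and $m\le M$, \eqref{eq:ell} now gives
\[
B\ll m\ell\log N\ll M^{1+D/2}(\log N)^{1+D}.
\]
This is a contradiction if $C$ is large enough. \qed

\section{Proof of Theorem \ref{thm:main}}
In this section, $o(1)$ refers to $H\to\infty$, uniformly for $x\ge H^d$. Put
\[
B=CN^{1+D/2}(\log N)^{1+D},\qquad\eta=e^{-B}.
\]
Our choice of $N$ gives $N\le B\ll\log H/\log_2H$. So $2^N$ and $\eta^{-1}$ are both $H^{o(1)}$. By Theorem \ref{thm:sep}, there is a $B$-separated set $\D$ of $d$-free integers up to $N$ with
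\begin{equation}\label{eq:mass}
\sum_{n\in\D}\frac{|b_n|}{n^\sigma}\gg\frac1{(\log N)^3}\sideset{}{^\flat}\sum_{n\le N}\frac{|b_n|}{n^\sigma}.
\end{equation}

Let $t_0=x^{1/d}\ge H$ and $H_1=2^{-d}H$. For $t\in[t_0,t_0+H_1]$ we have $t^d\in[x,x+Hx^{1-1/d}]$. Fix a smooth function $W\ge0$, supported in $[0,1]$, with integral $1$. For a small constant $0<c_0\le1/2$ and real phases $\vartheta_n$, define
\[
g(t)=\frac1{H_1}W\Big(\frac{t-t_0}{H_1}\Big)\prod_{n\in\D}\big(1+2c_0\cos(\lambda_nt+\vartheta_n)\big)\ \ge0 .
\]
For $\varepsilon\in\{0,\pm1\}^\D$, put $|\varepsilon|=\sum|\varepsilon_n|$ and $s_\varepsilon=\sum\varepsilon_nn^{1/d}$. Then $|s_\varepsilon|\le N^2$ and $\sum_\varepsilon c_0^{|\varepsilon|}\le2^N$. Expanding the product, we have for every integer $n\ge0$
\[
g_n:=\int g(t)e^{i\lambda_nt}dt=\sum_\varepsilon c_0^{|\varepsilon|}e^{-i\varepsilon\cdot\vartheta}\,\mathcal I(n^{1/d}-s_\varepsilon),
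\]
where $\mathcal I(u)=\int W(v)e^{iC_0u(t_0+H_1v)}dv$. This function satisfies $\mathcal I(0)=1$, $|\mathcal I(u)|\le1$, and $\mathcal I(u)\ll_j(H|u|)^{-j}$ for every $j$. By separation, $\int g=g_0=1+o(1)$. Moreover $\|g^{(J)}\|_1\ll2^NN^{2J}=H^{o(1)}$. The error term in Lemma \ref{lem:vor} is therefore $o(1)$.

Write $F_1=\Re F$, $F_2=\Im F$, and
\[
f_{1,n}=\big(C_+b_n+\overline{C_-b_n}\big)n^{-\sigma},\qquad f_{2,n}=-i\big(C_+b_n-\overline{C_-b_n}\big)n^{-\sigma}.
\]
These coefficients are $\ll n^{O(1)}$, and
\begin{equation}\label{eq:f12}
|f_{1,n}|+|f_{2,n}|\ge2|C_+b_n|n^{-\sigma}.
\end{equation}
For $h=1,2$, Lemma \ref{lem:vor} gives
\[
\int F_h\,g=\Re\sum_{n\ge1}\sum_\varepsilon f_{h,n}\,c_0^{|\varepsilon|}e^{-i\varepsilon\cdot\vartheta}\,\mathcal I(n^{1/d}-s_\varepsilon)+o(1).
\]
We divide the pairs $(n,\varepsilon)$ according to the size of $u=n^{1/d}-s_\varepsilon$.

\emph{Case $|u|\ge\eta/2$.} Here $|u|\gg\eta N^{-2}n^{1/d}$. For a large fixed $j$, these pairs contribute
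\[
\ll2^N\sum_{n\ge1}n^{O(1)}\big(H\eta N^{-2}n^{1/d}\big)^{-j}=o(1).
\]

\emph{Case $0<|u|<\eta/2$.} Here $n\le(2N^2)^d$, and by separation each $n$ occurs with at most one $\varepsilon$. The number $u$ is a nonzero algebraic integer of degree at most $d^{|\varepsilon|+1}$, and its conjugates have modulus at most $3N^2$. Taking its norm gives
\[
d^{|\varepsilon|+1}\log(3N^2)\ge B\ge N .
\]
Thus $|\varepsilon|\ge\log N/(2\log d)$ for large $N$. These pairs contribute $\ll N^{O(1)}c_0^{\log N/(2\log d)}$. We fix $c_0$ so small that this is $o(1)$.

\emph{Case $u=0$.} By Besicovitch's theorem \cite{Bes}, the positive $d$-th roots of the $d$-free integers are linearly independent over $\Q$. Since $n^{1/d}$ is a positive integer multiple of one of them, we must have $n\in\D$, and $\varepsilon$ is the corresponding unit vector.

We have shown that, uniformly in the phases,
\[
\int F_h\,g=c_0\Re\sum_{n\in\D}f_{h,n}e^{-i\vartheta_n}+o(1).
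\]
Choose first $\vartheta_n=\arg f_{h,n}$, and then $\vartheta_n=\pi+\arg f_{h,n}$. Since $g\ge0$ and $\int g=1+o(1)$, there are points $t_\pm\in[t_0,t_0+H_1]$ with
\begin{equation}\label{eq:last}
\pm F_h(t_\pm)\ge\frac{c_0}2\sum_{n\in\D}|f_{h,n}|-o(1).
\end{equation}
By \eqref{eq:mass} and \eqref{eq:f12}, this proves \eqref{eq:main} for one of the two values of $h$, with $y_\pm=t_\pm^d$.

If the $a_n$ are real, then $F_2=0$. In that case \eqref{eq:last} forces $\sum_{n\in\D}|f_{2,n}|=o(1)$, and so \eqref{eq:f12} allows us to take $h=1$. \qed

\section{The classical problems: Proofs of Theorems \ref{thm:cusp}--\ref{thm:lattice}}
Suppose that
\begin{equation}\label{eq:primes}
\sum_{p\le N}|b_p|\gg\frac{N^{\sigma_1}}{\log N},\qquad\text{where }0<\sigma_1-\sigma\le\frac12 .
\end{equation}
Apply Theorem \ref{thm:main} with $H=x^\epsilon$, for a fixed $0<\epsilon\le1/d$. The right side of \eqref{eq:main} is then
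\[
\gg N^{\sigma_1-\sigma}(\log N)^{-4}\gg(\log x)^{\nu(\sigma_1-\sigma)}(\log_2x)^{-5}.
\]
When $\delta=\sigma_1=1$, the exponents $\theta$ and $\nu(\sigma_1-\sigma)$ are the numbers $\theta$ and $\kappa$ of Theorem \ref{thm:higher}. For $d=2$ we have $\nu=2/3$. It remains to verify \eqref{eq:primes} in each case.

\subsection{Cusp forms}
Here $d=2$, $\delta=1$ and $b_n=\lambda_f(n)$. For a unitary cuspidal representation $\pi$ of $\mathrm{GL}_m$ over $\Q$, the prime number theorem for Rankin--Selberg $L$-functions states that
\[
\sum_{p^j\le N}|a_\pi(p^j)|^2\log p\sim N,
\]
where $a_\pi(p^j)$ is the sum of the $j$-th powers of the Satake parameters; see \cite{LWY}. For $f$, the terms with $j\ge2$ are negligible by the bounds of Deligne and of Kim and Sarnak. So $\sum_{p\le N}\lambda_f(p)^2\gg N/\log N$.

We also have $\sum_{p\le N}\lambda_f(p)^4\ll N/\log N$. In the holomorphic case this follows from Deligne's bound. In the Maass case it follows from the same prime number theorem for the Gelbart--Jacquet lift, whose coefficient at $p$ is $\lambda_f(p)^2-1$. H\"older's inequality now gives \eqref{eq:primes} with $\sigma_1=1$.

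For $\tau(n)$ we use $\delta=12$, $\sigma=25/4$ and $\sigma_1=13/2$. This proves Theorem \ref{thm:cusp}.

\subsection{Higher degree}
Symmetric power $L$-functions belong to $\mathcal C_d$ by the theorem of Newton and Thorne \cite{NT}. By the Sato--Tate law, $|b_p|\ge1$ for a positive proportion of primes. For a product of Dirichlet $L$-functions, $b_p=d$ whenever $p$ is congruent to $1$ modulo all the conductors. For $\zeta_{\mathbb K}^k$, $b_p=d$ whenever $p$ splits completely in $\mathbb K$. In each case \eqref{eq:primes} holds with $\delta=\sigma_1=1$, and Theorem \ref{thm:higher} follows.

\subsection{Lattice points}
For the two binary forms, $d=2$, $\delta=1$ and $b_n=a_n$. Every prime $p\equiv1\pmod{20}$ is represented by both forms, so we may take $\sigma_1=1$.

For three squares, $d=2$, $\delta=3/2$ and $\sigma=1+\rho/2$. The theorems of Gauss and Siegel give $b_p\gg p^{1/2-\epsilon}$ for $p\equiv1\pmod4$. So we may take $\sigma_1=3/2-\epsilon$ for any small $\epsilon>0$. This proves Theorem \ref{thm:lattice}. \qed

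\section{Concluding remarks}
We have not reached the expected exponent. Modelling the phases in \eqref{eq:heur} by independent random variables, as in \cite{Sound}, suggests $(\log x)^{1/4+o(1)}$ in Theorem \ref{thm:cusp}, and $\nu=1$ in general. The proof of Theorem \ref{thm:main} would give this, up to $(\log x)^{o(1)}$, if Theorem \ref{thm:sep} held with $M^{1+o(1)}$ in place of $M^{1+D/2}$. By the box principle, the exponent of $M$ cannot be smaller than $1$.

The entire excess $M^{D/2}$ comes from the number $\ell$ in \eqref{eq:ell}, which counts the typical values of a sum of $m$ roots of unity of order dividing $d$. The zero estimate and the Riesz product lose only logarithmic factors.

\end{document}
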